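\documentclass[conference]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb}
\usepackage{tikz}
\usetikzlibrary{cd}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newenvironment{proof}{\begin{IEEEproof}}{\end{IEEEproof}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\PR}{\mathsf{PR}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ty}{\mathcal{T}}
\newcommand{\Spc}{\mathcal{S}}
\newcommand{\Sk}{\mathfrak{S}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cx}{\mathsf{Cx}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\po}{po}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\colim}{colim}
\title{A Completeness Theorem for Synthetic Homotopy Theory}
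\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that homotopy type theory with propositional resizing is complete for the geometric statements of homotopy theory. These are statements about arbitrary types formed from finite limits, finite colimits, natural numbers and surjections, and they can refer to homotopy and homology groups in all degrees at once. Such a statement is provable in type theory if and only if ZFC with finitely many inaccessible cardinals proves it for spaces. Hence excluded middle, choice and Whitehead's principle can be removed from its proof. As corollaries, the type theory proves that the $2$-sphere is not an $n$-type for any $n$, the exponent theorems for spheres, and a form of the McGibbon--Neisendorfer theorem for all simply connected types.
\end{abstract}

\section{Introduction}

\emph{Homotopy type theory} \cite{hottbook} lets one argue about spaces without choosing a model for them. Spaces are built as higher inductive types, fibrations are classified by univalent universes, and the resulting theorems hold in every Grothendieck $\infty$-topos \cite{shulman2019}. The Blakers--Massey theorem \cite{hfll}, the calculation of $\pi_4(S^3)$ \cite{brunerie} and the Hurewicz theorem \cite{cs} have been established in this style. Each of them needed a new proof.

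Two things prevent us from reusing classical proofs. The first is \textbf{logic}. Classical arguments use excluded middle, choice and Whitehead's theorem, none of which is provable. In particular, a type need not be a cell complex. The second is \textbf{coherence}. Classical arguments use simplicial resolutions, operads and model categories, while type theory offers no direct way to form an infinite coherent diagram \cite{altenkirch}.

Uemura \cite{uemura} asked what effect univalence and higher inductive types have on type theory, and used gluing to limit what can be \emph{defined}. A closed polymorphic endofunction on loop spaces is a power map, because it is natural and $\pi_1(S^1)\cong\Z$ is provable. For higher loop spaces the same reasoning leads to the homotopy groups of spheres \cite{uemurafree}, and so to the question of what can be \emph{proved}. How much of classical homotopy theory is within reach of univalence and higher inductive types?

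In this paper we answer this question for \emph{geometric statements}. Such a statement assumes a finite diagram of types in which some squares are pullbacks or pushouts and some maps are surjective, and concludes that a certain map is surjective. The natural numbers can be described in this way, and with them the families $S^n$, $\Omega^nX$, $\pi_n(X)$ and $H_n(X)$, where $n$ is a variable and $X$ is an arbitrary type. Our main result, Theorem~\ref{thm:complete}, is the following.
\begin{quote}
\emph{Homotopy type theory with propositional resizing proves a geometric statement if and only if $\ZFC$ with finitely many inaccessible cardinals proves that it holds for spaces.}
\end{quote}
No classical axiom is added to the type theory, and no restriction is placed on the methods of the classical proof. Resizing serves only to supply proof-theoretic strength. Without it, every geometric statement still follows from a sentence about natural numbers which is classically equivalent to its validity in spaces (Theorem~\ref{thm:reduction}).

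As an application, we obtain type-theoretic versions of theorems whose classical proofs rely on large parts of homotopy theory. One of them concerns all simply connected types and rests classically on the Sullivan conjecture. The form of the conclusion is a real restriction. We can conclude that a map induces isomorphisms on all homotopy groups, but not that it is an equivalence, since Whitehead's principle is unprovable.

The main difficulty is to compare pushouts of arbitrary types with pushouts of spaces. We use a universe to remove pushouts from the statement. The family of all spans with contractible pushout carries a finite structure, given by W\"arn's zigzag construction \cite{warn}, which can be described without mentioning pushouts. In spaces, any family with this structure consists of spans with contractible pushout. The remaining conditions can be tested on finite complexes, and we treat them by a Henkin construction.

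Several ingredients come from earlier work. Our realization of finite complexes adapts Maunder's proof \cite{maunder} of the Kan--Thurston theorem \cite{kt}. It uses the acyclic types of Buchholtz, de Jong and Rijke \cite{bjr}, who suggested developing that theorem in type theory. For sets, the removal of classical logic from geometric statements is due to Barr \cite{barr} and Friedman \cite{friedman}, and Rathjen \cite{rathjen} treats the removal of choice. The corresponding Henkin constructions and the expressive power of finite sketches are studied in \cite{mr,ajmr}. Lurie \cite[Appendix A]{sag} extends Deligne's completeness theorem to $\infty$-toposes, and Maruyama \cite{maruyamageo} proves a separate geometric calculus complete for Grothendieck $\infty$-toposes. Results about Grothendieck $\infty$-toposes do not yield derivations in homotopy type theory, whose models may have nonstandard natural numbers and lack countable colimits. The recent internal language theorems \cite{maruyamail,il} compare type theory with all elementary $\infty$-toposes, whereas we compare it with spaces alone.

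\textbf{Organization.}
Section~\ref{sec:geom} defines geometric statements and shows what they can express. Section~\ref{sec:elim} eliminates pushouts, and Section~\ref{sec:real} realizes finite complexes as types. Section~\ref{sec:red} reduces a geometric statement to a sentence about natural numbers. Section~\ref{sec:complete} contains the completeness theorem and its applications.

\section{Geometric Statements}\label{sec:geom}

Let $\HH$ be the type theory of \cite{hottbook} with dependent products, dependent sums, identity types, finite coproducts, a unit type, natural numbers and univalent universes $\U_0:\U_1:\cdots$, each closed under pushouts. We assume only the universal property of pushouts, with no judgmental computation rule. Truncations are definable in $\HH$ \cite{rijke}. We write $\PR$ for propositional resizing \cite[Axiom 3.5.5]{hottbook}. A map is \emph{$n$-connected} or \emph{$n$-truncated} if its fibers are.

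For a context $\Gamma$, let $\Ty(\Gamma)$ be the $\infty$-category obtained from the type-theoretic fibration category of types over $\Gamma$ by inverting the homotopy equivalences. It is locally cartesian closed and has finite colimits, and these structures are given by the corresponding type formers. Context extension is slicing and substitution is pullback \cite{kapulkin,ap}. We only form diagrams of fixed finite shape in $\Ty(\Gamma)$. We write $\Spc$ for the $\infty$-category of spaces, about which we reason in $\ZFC$.

\begin{definition}
A \emph{sketch} $\Sk$ is a finite simplicial set $C$, its \emph{shape}, with finitely many axioms of the following forms.
\begin{enumerate}
\item A given vertex is terminal, or a given square $\Delta^1\times\Delta^1\to C$ is a pullback.
\item A given vertex is initial, or a given square is a pushout.
\item A given edge is surjective.
\end{enumerate}
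A \emph{model} of $\Sk$ in $\Ty(\Gamma)$ or $\Spc$ is a diagram $X$ of shape $C$ satisfying the axioms.
\end{definition}

Using degenerate pullback squares, we can also require an edge to be an equivalence or an embedding.

\begin{definition}
A \emph{geometric statement} $\Phi$ is a sketch with a distinguished edge $f$. It \emph{holds in spaces} if $f$ is surjective in every model in $\Spc$. An extension of $\HH$ by axioms \emph{proves} $\Phi$ if, for each of its contexts $\Gamma$ and each model in $\Ty(\Gamma)$, it derives in context $\Gamma$ that $f$ is surjective.
\end{definition}

\begin{example}\label{ex:express}
Each construction below can be added to a sketch, in the following sense. The type-theoretic construction satisfies the new axioms, and in $\Spc$ the new axioms force the new part of a model to be the classical construction.
\begin{enumerate}
\item Finite limits and colimits and the maps they induce. These include identity types, fibers, suspensions, joins and smash products, fiberwise over any base.
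\item The natural numbers. We require that $N$ is a set, that $z:1\to N$ and $s:N\to N$ form a coproduct diagram, and that the coequalizer of $\id$ and $s$ is terminal. These are Freyd's axioms.
\item Recursion. Let $F$ be an operation on types, pointed types or maps formed from (1). Adjoin a family $Y$ over $N$ with equivalences $z^*Y\simeq Y_0$ and $s^*Y\simeq F(Y)$. In $\Spc$ its fibers are the $F^n(Y_0)$. Sections defined by recursion are treated likewise. This gives $S^n$, $\Omega^nX$, sequential colimits and the primitive recursive functions.
\item Images, which are factorizations into a surjection and an embedding. Also set truncations, which are surjections onto a set with surjective diagonal. This gives the groups $\pi_n(X)$.
\item The spaces $K(\Z/p,n)$ for $p$ prime. They form a pointed family $K_n$ in which $K_0$ is a set with $p$ elements, $K_{n+1}$ is connected and $K_n\simeq\Omega K_{n+1}$. This gives
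\[\tilde H_n(X;\Z/p)=\colim_k\pi_{n+k}(X\wedge K_k).\]
\end{enumerate}
Formulas built from $=$, $\top$, $\bot$, $\wedge$, $\vee$ and $\exists$ over these sets define subobjects, by (1) and (4). For two such formulas, $\forall x(\psi\to\chi)$ says that the inclusion of $\psi\wedge\chi$ into $\psi$ is surjective. Thus it may be a hypothesis or the conclusion of a geometric statement.
\end{example}

The next lemma lets us assume that the shape is a poset.

\begin{lemma}\label{lem:poset}
Let $C$ be a finite simplicial set with finitely many diagrams $D_i\to C$ indexed by finite posets. Then the $\infty$-category presented by $C$ is a localization of a finite poset $P$, and each given diagram lifts, up to equivalence, to a monotone map $D_i\to P$.
\end{lemma}
\begin{proof}
Every finite simplicial set receives a universally localizing map from a finite poset \cite[Tag 02MU]{kerodon}. Such maps are localizations and are closed under pullback and composition. Choose such maps $P_0\to C$ and $Q_i\to D_i\times_CP_0$. Then $Q_i\to D_i$ is a localization.

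Let $P$ be the Grothendieck construction of the diagram formed by the spans $D_i\leftarrow Q_i\to P_0$. It is a finite poset. Inverting its cocartesian edges gives the colimit of this diagram of $\infty$-categories \cite[Corollary 3.3.4.3]{htt}. Invert also the edges at which $P_0$ and the $Q_i$ are localized. The result is the colimit of the spans $D_i\xleftarrow{\id}D_i\to C$, which is $C$.
\end{proof}

Moving the axioms to $P$ and declaring the inverted edges to be equivalences, we obtain a sketch with the same models.

\begin{remark}\label{rem:closed}
Reedy fibrant diagrams of $\U_i$-small types on a finite poset are classified by a finite context of type families \cite{shulman2015}. The axioms of a sketch are propositions in this context. So a geometric statement gives a closed type for each universe, and a theory proving the statement inhabits these types.
\end{remark}

\section{Elimination of Pushouts}\label{sec:elim}

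In this section we replace the pushout axioms of a sketch by conditions that can be tested on finite complexes.

\begin{definition}
A span $B\xleftarrow{f}A\xrightarrow{g}B'$ is \emph{linked} if for all $x,y:A$ there merely exist $n\ge1$ and points $x=x_0,x_1,\dots,x_{2n}=y$ with $fx_{2i}=fx_{2i+1}$ and $gx_{2i+1}=gx_{2i+2}$ for $i<n$. A \emph{basic sketch} is a finite simplicial set with finitely many axioms of the following forms.
\begin{enumerate}
\item A vertex is terminal, or a square is a pullback.
\item A finite, possibly empty, family of edges with a given target is jointly surjective.
\item A span is linked.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:elim}
For every sketch $\Sk$ there is a basic sketch $\Sk'$, whose shape contains that of $\Sk$, with the following properties.
\begin{enumerate}
\item Every model of $\Sk$ in $\Ty(\Gamma)$ or $\Spc$ extends to a model of $\Sk'$.
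\item Every model of $\Sk'$ in $\Spc$ restricts to a model of $\Sk$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of the section. We write a span as $Z=(Z^l\leftarrow Z^m\to Z^r)$ and its pushout as $\po Z$. Given a map of spans $Y\to Z$, define a span $Y'$ by
\[
Y'^l=Y^l,\quad Y'^m=Y^l\times_{Z^l}Z^m,\quad Y'^r=Y'^m\sqcup_{Y^m}Y^r.
\]
Let $Y^+$ be obtained from $Y'$ by the same operation with $l$ and $r$ exchanged. There are maps $Y\to Y'\to Y^+\to Z$. We use the following result, which holds in $\HH$ and in $\Spc$.

\begin{lemma}\label{lem:zigzag}
\cite[Section 3]{warn} Let $Y_0\to Z$ be a map of spans and put $Y_{k+1}=Y_k^+$. Then $\colim_kY_k$ is the pullback of $Z$ along $\po Y_0\to\po Z$.
\end{lemma}

\subsection{Construction of the Basic Sketch}

A basic sketch can say that an object is empty, by using the empty family. It can describe a binary coproduct by two jointly surjective embeddings with empty pullback.

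It can also describe the natural numbers. Require that $N$ is a set, that $z:1\to N$ and $s:N\to N$ form a coproduct diagram, and that the span
\[
N\xleftarrow{[\id,\id]}N+N\xrightarrow{[\id,s]}N
\]
is linked. The type $\N$ satisfies these axioms. For a model in $\Spc$, the subset $\{s^kz\mid k\in\N\}$ is closed under images and preimages along $s$. By linkedness it is all of $N$, so $N\cong\N$.

To form $\Sk'$, drop the pushout axioms of $\Sk$ and keep the others. Adjoin $(N,z,s)$ as above and the following data:
\begin{itemize}
\item an object $I$ and a span $Z$ over $I$;
\item a surjection $J\to I$;
\item spans $Y$ and $Y'$ over the pullback of $Z$ to $J\times N$, and maps $Y\to Y'\to s^*Y$ over that pullback.
\end{itemize}
Here $Y'$ is a new symbol. Auxiliary limits, coproducts and composites are adjoined as needed.

The span $Z$ over $I$ is a square with last vertex $I$. A \emph{certificate} for another square is a cube exhibiting it as the pullback of this square along a map from its last vertex to $I$. A certificate involves only finitely many simplices and pullback axioms. We complete $\Sk'$ as follows.
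\begin{enumerate}
\item[(a)] The object $z^*Y^m$ is empty, and $z^*Y^l\to J\leftarrow z^*Y^r$ is a coproduct diagram.
\item[(b)] The maps $Y^l\to Y'^l$ and $Y'^r\to s^*Y^r$ are equivalences.
\item[(c)] We adjoin certificates for the squares
\[
\begin{tikzcd}[column sep=small]
Y^m\arrow[r]\arrow[d]&Y^r\arrow[d]&Y'^m\arrow[r]\arrow[d]&Y'^l\arrow[d]\\
Y'^m\arrow[r]&Y'^r&s^*Y^m\arrow[r]&s^*Y^l.
\end{tikzcd}
\]
\item[(d)] For $v\in\{l,m,r\}$, let $t$ be the composite $Y^v\to s^*Y^v\to Y^v$. It is a map over $J\times_IZ^v$. We adjoin a certificate for
\[
\begin{tikzcd}
Y^v+Y^v\arrow[r,"{[\id,t]}"]\arrow[d,"{[\id,\id]}"']&Y^v\arrow[d]\\
Y^v\arrow[r]&J\times_IZ^v.
\end{tikzcd}
\]
\item[(e)] We adjoin a certificate for each square that $\Sk$ declares to be a pushout.
\end{enumerate}

\subsection{Models of the Basic Sketch}

\begin{IEEEproof}[Proof of Theorem \ref{thm:elim}]
(1) Let $X$ be a model in $\Ty(\Gamma)$, and choose a universe $\U$ containing its finitely many types. Let $I$ be the type of spans in $\U$ with contractible pushout, and let $Z$ be the tautological family. Pushouts are stable under pullback. Hence, by univalence, a pushout square has a certificate whenever its three maps to the last vertex have $\U$-small fibers. This gives (e).

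Put $J=Z^l+Z^r$. It surjects onto $I$ because each $\po Z_i$ is inhabited. A point $j$ over $i$ determines a span $Y_0$ over $Z_i$ of the form $1\leftarrow0\to0$ or $0\leftarrow0\to1$. Define $Y_k$ and $Y'_k$ as in Lemma~\ref{lem:zigzag}, by recursion into the type of small spans over $Z_i$. Let $Y$ and $Y'$ be the resulting families over $J\times\N$. Then (a) and (b) hold, and the squares in (c) are pushouts.

Both $\po Y_0$ and $\po Z_i$ are contractible, so $\colim_kY_k\to Z_i$ is an equivalence by Lemma~\ref{lem:zigzag}. This says that the squares in (d) are pushouts. The squares in (c) and (d) are total spaces of families of small squares, so they have certificates.

The same construction works in $\Spc$. In place of $\U$ we use the $\kappa$-small spaces for a sufficiently large uncountable regular cardinal $\kappa$.

(2) Consider a model of $\Sk'$ in $\Spc$. We show by induction on $n\ge-2$ that $\po Z_i$ is $n$-connected for every point $i$ of $I$. The case $n=-2$ is vacuous.

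Assume the claim for $n$. For every certified square, the comparison map from the pushout to the last vertex is then $n$-connected, because each of its fibers is some $\po Z_i$. Fix $i$ and choose $j\in J$ over it. Since $N\cong\N$, taking fibers over $j$ gives a sequence of spans
\[
Y_0\to Y'_0\to Y_1\to Y'_1\to\cdots
\]
over $Z_i$. By (a), $\po Y_0$ is contractible. By (b) and pushout pasting, the maps $\po Y_k\to\po Y'_k$ and $\po Y'_k\to\po Y_{k+1}$ are cobase changes of the comparison maps of the squares (c), restricted to the fiber over $(j,k)$. Hence they are $n$-connected. By (d), each map $\colim_kY_k^v\to Z_i^v$ is $n$-connected.

The $n$-connected maps are closed under composition and under colimits of arrows. Therefore the composite
\[
1\simeq\po Y_0\to\colim_k\po Y_k\simeq\po(\colim_kY_k)\to\po Z_i
\]
is $n$-connected. This means that $\po Z_i$ is $(n+1)$-connected, which completes the induction.

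By Whitehead's theorem in $\Spc$, every $\po Z_i$ is contractible. So every certified square is a pushout, and (e) gives the pushout axioms of $\Sk$.
\end{IEEEproof}

\section{Realization of Finite Complexes}\label{sec:real}

In this section we work in $\HH$. A \emph{complex} is a finite set of nonempty finite subsets of $\N$ that is closed under nonempty subsets. Complexes form a poset $\Cx$ under inclusion. For a simplex $\sigma$, we write $\bar\sigma$ and $\partial\sigma$ for the complexes of its faces and of its proper faces. A \emph{cone} is a join $v*L$, where $v$ is not a vertex of $L$ and $L$ may be empty.

We need a realization of complexes whose dimension is a variable of the type theory, and it must be coherent. We obtain it from functors with values in $1$-types. Such a functor is a finite amount of data, namely a pseudofunctor. Let $D$ be a fixed finite poset and $D\to\Cx$ a monotone map in a context $\Gamma$. Composing with such a functor gives a diagram $D\to\Ty(\Gamma)$, because the $1$-types in $\Ty(\Gamma)$ form a $(2,1)$-category. This is natural in $D$ and $\Gamma$. The same is therefore true of the pushout of a span of such functors.

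\begin{proposition}\label{prop:real}
There is a span of functors from $\Cx$ to $1$-types whose pushout $\rho$ has the following properties.
\begin{enumerate}
\item The type $\rho\emptyset$ is empty, and $\rho(L\cup L')$ is the pushout of $\rho L\leftarrow\rho(L\cap L')\to\rho L'$.
\item If $L$ is a cone, then $\rho L$ is contractible.
\end{enumerate}
\end{proposition}

Call a $0$-truncated map between $1$-types \emph{faithful}. A type is \emph{acyclic} if its suspension is contractible, and a map is acyclic if its fibers are. We use three known facts.
\begin{itemize}
\item The pushout of two faithful maps is a $1$-type, and the two maps into it are faithful \cite[Section 5]{warn}.
\item The acyclic maps are the epimorphisms, and they are closed under composition, base change and cobase change \cite[Section 2]{bjr}.
\item There is an acyclic $1$-type $G$ with a faithful map $S^1\to G$, namely the classifying type of Higman's group with one of its generators \cite[Section 7]{bjr}.
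\end{itemize}
We point $G$ by the image of the base point of $S^1$.

\begin{lemma}\label{lem:double}
Let $A\to D$ be faithful and put $E=D\sqcup_A(A\times G)$. There is a faithful map $\theta:D\sqcup_AD\to E$ which restricts to the canonical map on the first copy of $D$.
\end{lemma}
\begin{proof}
Put $E_0=D\sqcup_A(A\times S^1)$. The map $E_0\to E$ is the cobase change of $A\times S^1\to A\times G$ along a faithful map, so it is faithful.

Pull the connected double cover of $S^1$ back along the projection $E_0\to S^1$. By flattening, the resulting cover $E_1$ consists of two copies of $D$ joined by two cylinders on $A$. That is, $E_1$ is the pushout of the faithful maps
\[
D\sqcup_AD\leftarrow A+A\to A.
\]
So the composite $\theta:D\sqcup_AD\to E_1\to E_0\to E$ is faithful.
\end{proof}

\begin{lemma}\label{lem:TU}
There is a natural transformation $T\to U$ between functors from $\Cx$ to $1$-types with the following properties.
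\begin{enumerate}
\item The maps $TL\to UL$, and the maps $TL\to TL'$ and $UL\to UL'$ for $L\subseteq L'$, are faithful.
\item The type $T\emptyset$ is empty. If $\partial\tau\subseteq L$ and $\tau\notin L$, then $T(L\cup\bar\tau)$ is the pushout of $TL\leftarrow T\partial\tau\to T\bar\tau$.
\item All the types $UL$ and $T\bar\tau$ are acyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
Enumerate the nonempty finite subsets of $\N$ so that each follows its proper faces. Let $W_n$ consist of the first $n$ of them. We define the functors on the subcomplexes of $W_n$ by recursion on $n$, each stage extending the previous one. This suffices, since every complex lies in some $W_n$. Start with $T\emptyset=0$ and $U\emptyset=1$.

Let $W_{n+1}=W_n\cup\{\sigma\}$. Apply Lemma~\ref{lem:double} to $A=T\partial\sigma$ and $D=U\partial\sigma$. The new subcomplexes are the $L^\sigma=L\cup\{\sigma\}$ with $\partial\sigma\subseteq L\subseteq W_n$. Put
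\[
TL^\sigma=TL\sqcup_AD,\qquad UL^\sigma=UL\sqcup_DE.
\]
Define $TL^\sigma\to UL^\sigma$ as the composite
\begin{equation}\label{eq:TU}
TL\sqcup_AD\to UL\sqcup_AD\to UL\sqcup_DE,
\end{equation}
where the second map is induced by $\theta$ and the equivalence $UL\sqcup_AD\simeq UL\sqcup_D(D\sqcup_AD)$. This arrow is functorial in $L$ and receives a natural map from the arrow $TL\to UL$. An inclusion of an old complex into $L^\sigma$ factors through $L$, so these data extend the functors.

We check (1). The map $TL\to TL^\sigma$ is faithful, and $TL^\sigma\to TL'^\sigma$ is the cobase change of $TL\to TL'$ along it. The same argument applies to $U$. The first map in \eqref{eq:TU} is the cobase change of $TL\to UL$ along $TL\to TL^\sigma$. The second is the cobase change of $\theta$ along $D\sqcup_AD\to UL\sqcup_AD$. This last map is faithful, being the cobase change of $D\to UL$ along $D\to D\sqcup_AD$.

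For $\tau=\sigma$, property (2) holds by definition. For other $\tau$ it follows from the previous stage by pushout pasting.

For (3), we have $T\bar\sigma\simeq D$, which is acyclic. Also $UL^\sigma\simeq UL\sqcup_A(A\times G)$ maps to the acyclic type $UL$ by a cobase change of the acyclic map $A\times G\to A$. Hence $UL^\sigma$ is acyclic.
\end{proof}

\begin{IEEEproof}[Proof of Proposition \ref{prop:real}]
Regard $L$ as its set of simplices, and let $\rho L$ be the pushout of
\[
L\longleftarrow\textstyle\sum_{\tau\in L}T\bar\tau\longrightarrow TL.
\]
All three functors have property (1). For $T$ this follows from Lemma~\ref{lem:TU} by adding one simplex at a time. Hence $\rho$ has property (1).

The left map of the span is acyclic, so $T\bar\sigma\to\rho\bar\sigma$ is an epimorphism. This map is constant, because the summand $\tau=\sigma$ maps to $T\bar\sigma$ by the identity. Cancelling the epimorphism shows that the identity of $\rho\bar\sigma$ is constant. Thus $\rho\bar\sigma$ is contractible.

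For a cone $v*L$ we use induction on the number of simplices of $L$. If $L$ is empty, the cone is a vertex. Otherwise choose a maximal simplex $\tau$. The cone is the union of $v*(L\setminus\{\tau\})$ and the simplex $v*\bar\tau$, which meet in $v*\partial\tau$. All three have contractible realization, and (1) applies.
\end{IEEEproof}

An inclusion $L\subseteq L\cup Q$ is \emph{elementary} if $Q$ and $L\cap Q$ are cones. A finite composite of elementary inclusions is \emph{anodyne}. By Proposition~\ref{prop:real}, $\rho$ sends anodyne inclusions to equivalences.

\section{Reduction to the Natural Numbers}\label{sec:red}

\begin{definition}
A \emph{covering sentence} is given by a primitive recursive function $h$ and primitive recursive relations $R$ and $F$. It asserts that every predicate $P$ on $\N$ satisfying
\begin{equation}\label{eq:cover}
P(0)\wedge\forall r\,\bigl(P(hr)\to\exists k\,(R(r,k)\wedge P(k))\bigr)
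\end{equation}
also satisfies $\exists k\,(F(k)\wedge P(k))$. In type theory, $P$ takes values in the propositions of any universe and $\exists$ is truncated.
\end{definition}

\begin{theorem}[Reduction Theorem]\label{thm:reduction}
For every geometric statement $\Phi$ there is a covering sentence $\varphi$ with the following properties.
\begin{enumerate}
\item Every extension of $\HH$ by axioms that proves $\varphi$ also proves $\Phi$.
\item In $\ZFC$ the following are equivalent: $\varphi$; $\Phi$ holds in spaces; $\Phi$ holds for models consisting of countable CW complexes.
\end{enumerate}
\end{theorem}

We first simplify $\Phi$. Adjoin a point of the target of the distinguished edge, and the fiber $e$ over that point. It suffices to treat the assertion that $X_e$ is merely inhabited in every model $X$. In type theory we recover $\Phi$ by extending the context with a variable for the point.

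By Theorem~\ref{thm:elim} we may replace the sketch by a basic one. By Lemma~\ref{lem:poset} we may take its shape to be a finite poset $C$. We fix this basic sketch and $e\in C$ for the rest of the section.

\subsection{Tests}

A \emph{$C$-complex} is a monotone map $K:C\to\Cx$. Inclusions, unions and intersections are levelwise. For a complex $L$, let $L[c]$ have value $L$ at every $d\ge c$ and be empty elsewhere. We write $v$ and $uv$ for the complexes generated by a vertex and by an edge.

Given $X:C\to\Ty(\Gamma)$ and a variable $C$-complex $K$, define
\[
M(K)=\int_{c\in C}(\rho K_c\to X_c).
\]
This end is a finite limit of function types, so it is a type depending on $K$. For $X:C\to\Spc$ we use the same notation, with the usual realization $|K_c|$ in place of $\rho K_c$. In both settings we have the following properties.
\begin{enumerate}
\item[(M1)] $M(\emptyset)$ is contractible, and
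\[M(K\cup K')\simeq M(K)\times_{M(K\cap K')}M(K').\]
\item[(M2)] If $K\subseteq K'$ is levelwise anodyne, then $M(K')\to M(K)$ is an equivalence.
\item[(M3)] Call $K$ \emph{principal at $c$} if $K_d$ is a cone for $d\ge c$ and is empty otherwise. Then $M(K)\simeq X_c$. Moreover, $M$ sends any fixed finite diagram of inclusions of principal $C$-complexes to the corresponding part of $X$.
\end{enumerate}
The first two follow from Proposition~\ref{prop:real}. For the third, the realization of $K$ is the corepresentable diagram at $c$, and we apply the Yoneda lemma. Corepresentable diagrams on a poset are subterminal, so these identifications are unique and hence coherent.

A \emph{test} is a $C$-complex $A$ with a countable family of inclusions $A\subseteq B_j$. The diagram $X$ \emph{passes} it if the maps $M(B_j)\to M(A)$ are jointly surjective. We attach tests to each axiom, allowing any choice of distinct names for the vertices.
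\begin{itemize}
\item \emph{Limits.} If $a$ is declared terminal, put $A^0=\emptyset$. If the square $a\le b,c\le d$ is declared a pullback, put
\[A^0=u[b]\cup v[c]\cup uv[d].\]
For a new vertex $p$, let $p*A$ have value $p*A_x$ at $x\ge a$ and be empty elsewhere. Put $A^{n+1}=(p*A^n)\cup(q*A^n)$, with new vertices $p$ and $q$. For each $n$ we take the test consisting of the single inclusion $A^n\subseteq p*A^n$.
\item \emph{Surjections.} For a jointly surjective family $a_j\le d$, take $A=v[d]$ and $B_j=w[a_j]\cup vw[d]$.
\item \emph{Linked spans.} For a linked span $b\ge a\le c$, take $A=u[a]\cup v[a]$. For $n\ge1$, let $B_n$ be a path from $u$ to $v$ with $2n$ edges. Its vertices are placed at $a$, and its edges alternately at $b$ and $c$.
\end{itemize}

\begin{lemma}\label{lem:tests}
A model in $\Ty(\Gamma)$ or $\Spc$ passes all tests. In type theory this holds with $n$ and the names of the vertices as variables. Conversely, a diagram in $\Spc$ that passes all tests is a model.
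\end{lemma}
\begin{proof}
For a limit axiom, let $g_n:M(p*A^n)\to M(A^n)$ be the restriction. In the terminal case $g_0$ is $X_a\to1$. In the pullback case $A^0$ is the union of $u[b]\cup uv[d]$ and $v[c]\cup uv[d]$, which meet in $uv[d]$. These are principal at $b$, $c$ and $d$, and $p*A^0$ is principal at $a$. So $g_0$ is the map $X_a\to X_b\times_{X_d}X_c$. In either case the axiom says that $g_0$ is an equivalence.

By (M1), $g_{n+1}$ has the form
\[
M(r*A^{n+1})\to M(p*A^n)\times_{M(A^n)}M(q*A^n).
\]
Both components are equivalences by (M3), so $g_{n+1}$ is equivalent to the diagonal of $g_n$. If $g_0$ is an equivalence, then so is every $g_n$, by induction on $n$. Conversely, a map of spaces is an equivalence if it and all its iterated diagonals are surjective.

For a surjectivity axiom, (M3) identifies $M(B_j)\to M(A)$ with $X_{a_j}\to X_d$.

For a linked span, $M(A)\simeq X_a\times X_a$. By (M1) and (M3), an edge at $b$ with endpoints at $a$ is sent to $X_a\times_{X_b}X_a$, and similarly for $c$. By (M1) and induction, the image of $M(B_n)$ consists of the pairs joined by a chain of length $2n$.
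\end{proof}

\subsection{Rules}

A \emph{rule} has a $C$-complex $K$ as premise and a countable family of $C$-complexes as outcomes. There are two kinds.
\begin{enumerate}
\item[(R1)] For a levelwise anodyne inclusion $K\subseteq K'$, the only outcome is $K'$.
\item[(R2)] For a test with $A\subseteq K$, the outcomes are the $K\cup B_j$. Here the vertices of $B_j$ outside $A$ are named by the least numbers that do not occur in $K$.
\end{enumerate}
In (R2) we have $K\cap B_j=A$, since at each level every simplex of $B_j$ outside $A$ contains a new vertex.

Call a predicate $P$ on $C$-complexes \emph{closed} if $P(\emptyset)$ holds and, whenever $P$ holds for the premise of a rule, it holds for some outcome. We define $\varphi$ to be the following sentence.
\begin{quote}
Every closed predicate holds for some $K$ with $K_e\ne\emptyset$.
\end{quote}
Complexes and rules are specified by finite data. After coding them by numbers, $\varphi$ is a covering sentence.

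The rules mention only inclusions. The next lemma, which we use classically, shows that this is enough. Subdivision is levelwise. A simplicial map of $C$-complexes is a single map on vertices that is simplicial at each level.

\begin{lemma}\label{lem:embed}
Let $g:\sd^nA\to K$ be a simplicial map of $C$-complexes. There is a levelwise anodyne extension $K\subseteq K'$ containing a copy of $A$ whose inclusion is naturally homotopic to $|g|$.
\end{lemma}
\begin{proof}
Take a copy $A'$ of $\sd^nA$ on new vertices, and order these vertices. For each simplex $v_0<\dots<v_k$ of $A'_c$ and each $i\le k$, add to $K_c$ the simplex
\[
\{v_0,\dots,v_i\}\cup\{gv_i,\dots,gv_k\}
\]
and its faces. This is the simplicial mapping cylinder. The prism gives a natural homotopy from the inclusion of $A'$ to $g$.

To see that this extension is anodyne, add the vertices of $A'_c$ in increasing order. Adding $v$ attaches the cone $v*L$ along $L$, where $L$ is the link of $v$ in the part built so far. By the displayed formula, $L$ is a cone with apex $gv$.

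The copy $A'$ is \emph{full}: a simplex at level $c$ whose vertices all belong to $A'$ lies in $A'_c$. Barycentric subdivision is a composite of stellar subdivisions. So it remains to undo one stellar subdivision of a full subcomplex while preserving fullness.

Suppose that $A'\subseteq K$ is full and is the stellar subdivision of $A''$ at a simplex $\sigma$, with new vertex $w$. At each level with $\sigma\in A''_c$, add to $K_c$ the cone $w*\bar\sigma*L_c$, where $L_c$ is the link of $\sigma$ in $A''_c$. By fullness it meets $K_c$ in the cone $w*\partial\sigma*L_c$, so the inclusion is elementary. The result contains $A''$ as a full subcomplex. The two inclusions of $|A''|=|A'|$ send each point into a common simplex, so the linear homotopy between them is defined and natural.
\end{proof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:reduction}]
(1) Let $X$ be a model in $\Ty(\Gamma)$, and put $P(K)=\|M(K)\|$. This predicate is closed. Indeed, (R1) is handled by (M2). For (R2), restrict an element of $M(K)$ to $A$. By Lemma~\ref{lem:tests} it merely extends to some $B_j$, and (M1) gives an element of $M(K\cup B_j)$.

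By $\varphi$ there merely exist $K$, an element of $M(K)$ and a vertex $v$ of $K_e$. Restriction to $v[e]$ gives a point of $X_e$.

(2) The same argument in $\Spc$ shows that $\varphi$ implies $\Phi$ for all spaces. It remains to construct a countable model with $X_e$ empty when $\varphi$ fails. So let $P$ be a closed predicate such that $P(K)$ implies $K_e=\emptyset$.

A \emph{task} consists of a test $(A,(B_j)_j)$, a number $n$, and a function $g$ from the vertices of $\sd^nA$ to $\N$. List the tasks so that each occurs infinitely often. We build a chain $\emptyset=K^0\subseteq K^1\subseteq\cdots$ of $C$-complexes satisfying $P$. If the function $g$ of the $i$-th task is not a simplicial map into $K^i$, put $K^{i+1}=K^i$. Otherwise apply (R1) to the extension given by Lemma~\ref{lem:embed}, then apply (R2) to the new copy of $A$. Let $K^{i+1}$ be an outcome satisfying $P$.

Put $X_c=|\bigcup_iK^i_c|$. Then $X_e$ is empty. By Lemma~\ref{lem:tests} it suffices to show that $X$ passes every test.

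In the domain $A$ of a test, each simplex occurs exactly at the levels above one element of $C$. Thus $|A|$ is a cell complex in the projective model structure on $C$-diagrams of topological spaces, and its colimit is the union of its levels. Every point of $M(A)$ is therefore represented by a continuous map $f$ on this union with $f|A_c|\subseteq X_c$ for all $c$. By compactness, $f$ takes values in some $|K^i|$.

Choose a simplicial approximation $g$ of $f$, defined on some $\sd^nA$. For each point $x$, the point $gx$ lies in the smallest closed simplex containing $fx$. Hence $g$ and the linear homotopy from $f$ to $g$ respect all levels. The corresponding task occurs at a stage after $i$. At that stage $g$ becomes homotopic to an inclusion of $A$ which extends to some $B_j$. So the given point of $M(A)$ is in the image of $M(B_j)$.
\end{IEEEproof}

\section{Completeness for Homotopy Type Theory}\label{sec:complete}

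We now prove the main theorem and give applications. Write $\ZFC_m$ for $\ZFC$ with the axiom that there are at least $m$ inaccessible cardinals. Call an axiom of type theory \emph{simplicially valid} if some $\ZFC_m$ proves it in the simplicial model \cite{kl}. Examples are excluded middle \cite{kllem}, resizing, choice and Whitehead's principle.

\begin{theorem}[Completeness Theorem]\label{thm:complete}
For a geometric statement $\Phi$, the following are equivalent.
\begin{enumerate}
\item $\HH+\PR$ proves $\Phi$.
\item Some extension of $\HH$ by simplicially valid axioms proves $\Phi$.
\item For some $m$, $\ZFC_m$ proves that $\Phi$ holds in spaces.
\end{enumerate}
\end{theorem}

In view of Theorem~\ref{thm:reduction}, what remains is a fact about sets. Its proof is the argument of Barr and Friedman, applied to universes.

\begin{lemma}\label{lem:barr}
If $\ZFC_m$ proves a covering sentence $\varphi$, then so does $\HH+\PR$.
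\end{lemma}
\begin{proof}
Let $\HH^c$ be the type theory with dependent products, dependent sums, identity types, a unit type and univalent universes, together with axioms for resizing, double negation elimination for propositions, and a set of natural numbers satisfying Peano's axioms. It has no higher inductive types. Existential quantifiers and set quotients are defined impredicatively.

First we show that $\HH^c$ proves $\varphi$, using the standard interpretation of sets as well-founded graphs (compare \cite[Section 10.5]{hottbook} and \cite{jkfx}). For $i\ge1$, let $V_i$ be the type of $\U_i$-small sets with a well-founded extensional relation and a root from which every element can be reached. These structures are rigid, so $V_i$ is a set. It satisfies the axioms of $\mathsf{ZF}$. Replacement needs no choice, since a small family of elements of $V_i$ is an actual family of graphs and has a small disjoint union.

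For the same reason, $V_1,\dots,V_m$ are Grothendieck universes in $V_{m+1}$. Given $P\subseteq\N$, the inner model $L[P]$ of $V_{m+1}$ satisfies $\ZFC$, and the heights of these universes are inaccessible in it. So it satisfies $\varphi$. The instance of $\varphi$ at $P$ quantifies only over natural numbers, and is therefore true.

Now work in $\HH+\PR$. Let $P$ satisfy \eqref{eq:cover}, and let $Q$ be the proposition $\exists k\,(F(k)\wedge P(k))$. Put
\[
jp=((p\to Q)\to Q).
\]
This is a Lawvere--Tierney topology. Call a type $A$ a \emph{sheaf} if $A\to(p\to A)$ is an equivalence for every proposition $p$ with $jp$. By resizing, this condition does not raise the level of $A:\U_i$ for $i\ge1$.

Sheaves include the unit type and are closed under dependent products, dependent sums and identity types. The type of $\U_i$-small sheaves is itself a sheaf: by univalence, the unique extension of a family $A$ of sheaves indexed by such a $p$ is $\prod_{x:p}A(x)$ (see \cite[Section 3]{rss}). It is univalent because being a sheaf is a proposition.

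The propositions among the sheaves are the $j$-closed ones, and the least of them is $Q$. So they satisfy resizing and double negation elimination. The sets among the sheaves form the usual topos of $j$-sheaves. Its natural numbers object is $\mathbf a\N$, where $\mathbf a$ is the associated sheaf functor on sets. Thus the sheaves interpret $\HH^c$, and $\varphi$ holds in this interpretation.

The functor $\mathbf a$ preserves finite limits, images and primitive recursive functions. Hence $\mathbf aP\subseteq\mathbf a\N$ satisfies \eqref{eq:cover} in sheaves. The conclusion of $\varphi$ for $\mathbf aP$ is $jQ$, that is, $(Q\to Q)\to Q$. Therefore $Q$ holds.
\end{proof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:complete}]
Resizing is simplicially valid, so (1) implies (2).

Assume (2). The closed type of Remark~\ref{rem:closed} for $\U_0$ is inhabited by a derivation using finitely many universes and axioms. Interpret it in the simplicial model, working in a suitable $\ZFC_m$. Pushouts are available there: by univalence their existence is a proposition, and it holds for each span of small Kan complexes. Every diagram of countable CW complexes on a finite poset has a small Reedy fibrant representative. So $\Phi$ holds for such diagrams, and Theorem~\ref{thm:reduction} gives (3).

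Assume (3), and let $\varphi$ be the covering sentence of Theorem~\ref{thm:reduction}. Then $\ZFC_m$ proves $\varphi$. By Lemma~\ref{lem:barr}, $\HH+\PR$ proves $\varphi$, and hence it proves $\Phi$.
\end{IEEEproof}

The statements we transfer below are geometric by Example~\ref{ex:express}. Each application is a single theorem of $\HH+\PR$, in which the numbers and types are quantified internally.

\begin{example}
Classically $\pi_n(S^2)\ne0$ for every $n\ge2$ \cite{imw}. Take as hypotheses a number $n\ge2$ and the triviality of $\pi_n(S^2)$, and take $\bot$ as conclusion. It follows that $\HH+\PR$ proves
\[
\textstyle\prod_{n\ge2}\neg\,\mathsf{isContr}(\pi_n(S^2)).
\]
In particular, it proves that $S^2$ is not an $n$-type for any $n$.
\end{example}

\begin{example}\label{ex:exp}
The exponent theorem of Cohen, Moore and Neisendorfer \cite{cmn,neis} says that, for an odd prime $p$, numbers $n,k\ge1$ and $x\in\pi_k(S^{2n+1})$,
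\[
(\exists r.\ p^rx=0)\to p^nx=0.
\]
Hence this is a theorem of $\HH+\PR$ about the spheres defined by iterated suspension.
\end{example}

\begin{example}
Let $X$ be a simply connected space whose reduced homology with coefficients in $\Z/p$ is nonzero but vanishes in all large degrees. McGibbon and Neisendorfer \cite{mn} deduced from Miller's solution of the Sullivan conjecture that infinitely many groups $\pi_n(X)$ have $p$-torsion.

So $\HH+\PR$ proves the following for every pointed simply connected \emph{type} $X$, prime $p$ and number $k$. If $\pi_n(X)$ and $\tilde H_n(X;\Z/p)$ vanish for all $n>k$, then $\tilde H_n(X;\Z/p)$ vanishes for all $n$. No cell structure, countability or decidability is assumed of $X$.
\end{example}

\begin{example}
We return to polymorphic functions. Let $k>3$, and let
\[
t:\textstyle\prod_{X:\U}\prod_{x:X}\Omega^3(X,x)\to\Omega^k(X,x)
\]
be natural, in the sense that $t(f\alpha)=f(t\alpha)$ for all maps $f$. By the abstraction theorem, every closed term of the type theory of \cite{uemurafree} has this property.

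Let $q$ be the product of the odd primes $p$ with $2p\le k$. Classically, $\pi_k(S^3)$ is finite and has no $p$-torsion for $2p>k$ \cite{serre}. Its $2$-primary part is killed by $4$ \cite{james}. By Example~\ref{ex:exp} the whole group is killed by $4q$, and this statement transfers. Every $\alpha$ is the image of the generator $\iota:\Omega^3S^3$ under some map $f$, and then $t\alpha=f(t\iota)$. Thus $\HH+\PR$ proves, for all $k>3$ and all natural $t$,
\[
\Bigl\|\textstyle\prod_{X:\U}\prod_{x:X}\prod_{\alpha:\Omega^3(X,x)}(t\alpha)^{4q}=\mathsf{refl}\Bigr\|.
\]
\end{example}

\begin{remark}
Theorem~\ref{thm:complete} fails if the conclusion may assert that a map is an equivalence. Whitehead's principle would be such a statement, and it is false in the model given by a non-hypercomplete $\infty$-topos \cite{shulman2019}. We can conclude that a map is $n$-connected for every $n$. This gives an equivalence when its source and target are truncated, or when Whitehead's principle is assumed.

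Nor can provability in (3) be replaced by truth, since the consistency of $\HH+\PR$ is itself a geometric statement.
\end{remark}

\section{Conclusion and Future Work}

For geometric statements, univalence and pushouts reduce homotopy theory to statements about the natural numbers. With resizing they prove exactly what set theory with finitely many inaccessible cardinals proves about spaces. Excluded middle changes which polymorphic functions exist \cite{uemura}, but over $\HH+\PR$ it adds no geometric theorems.

We leave two questions open. The first is which classical theorems transfer to $\HH$ without resizing. By Theorem~\ref{thm:reduction} it suffices to prove the associated covering sentences, which calls for a proof-theoretic analysis of the classical arguments. The second concerns statements with no hypotheses on the type variables. Suppose that a map between two constructions as in Example~\ref{ex:express} is provably an equivalence for all spaces. Our theorem shows that it is $n$-connected for all $n$ and all types. We do not know whether $\HH+\PR$ always proves that it is an equivalence.

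\end{document}
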